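# The exact threshold of nuclear norm minimization for planted cliques and bicliques

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ames and Vavasis proved that nuclear norm minimization recovers a clique of size $C\sqrt N$ planted in $G(N,p)$, for an unspecified constant $C$. They proved a similar result for bicliques. We determine the optimal constant in both theorems, for every edge density and every aspect ratio. The relaxation succeeds above an explicit threshold and fails below it. For cliques in $G(N,1/2)$ the threshold is about $1.326\sqrt N$, whereas the Ames–Vavasis certificate cannot work below $2\sqrt N$. The same proof gives the leading constant of the Lovász number of $G(N,p)$ for every fixed $p$, and the exact recovery threshold of the corresponding semidefinite program. This extends the recent theorem of Potechin and Xu for $p=1/2$.

## 1. Introduction

### The problem

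Fix $p\in(0,1)$ and put $\sigma=\sqrt{p/(1-p)}$. We treat two models together.

* **Clique model.** Here $G_0\sim G(N,p)$, and $G$ is obtained by turning a fixed set $V^*$ of $n$ vertices into a clique. We write $U=V$ for the vertex set and put $U^*=V^*$, $M=N$, $m=n$, $y=1$.
* **Biclique model.** Fix $y>0$. Here $G_0$ is a random bipartite graph with edge probability $p$ and sides $U,V$ of sizes $M=\lceil yN\rceil$ and $N$. The graph $G$ is obtained by adding all edges between fixed sets $U^*\subseteq U$ and $V^*\subseteq V$ of sizes $m$ and $n$.

Put $L=\sqrt{MN}$. Let $E(G)\subseteq U\times V$ be the set of adjacent pairs, together with the diagonal in the clique model. Up to scaling, the relaxation of Ames and Vavasis [3] is

$$
\min\Big\{\|X\|_*:\ X\in\mathbb R^{U\times V},\ \sum_{i,j}X_{ij}\ge1,\ X_{ij}=0\text{ for }(i,j)\notin E(G)\Big\}. \tag{NN}
$$

The planted solution is $X^*=\mathbf u\mathbf v^T/(mn)$, where $\mathbf u,\mathbf v$ are the indicator vectors of $U^*,V^*$. Let $\rho(G)$ be the reciprocal of the optimal value. If a matrix $Y$ equals $1$ on $E(G)$, then $\sum X_{ij}=\langle Y,X\rangle$ for every feasible $X$. Hence $\rho(G)\le\|Y\|$, where $\|\cdot\|$ is the spectral norm.

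In the clique model we also consider the Lovász number of the complement of $G$:

$$
\bar\vartheta(G)=\max\Big\{\sum_{i,j}X_{ij}:\ X\succeq0,\ \operatorname{tr}X=1,\ X_{ij}=0\text{ for }(i,j)\notin E(G)\Big\}. \tag{TH}
$$

In the same way, $\bar\vartheta(G)\le\lambda_{\max}(Y)$ for every symmetric $Y$ that equals $1$ on $E(G)$.

### Previous results

Ames and Vavasis [3] proved that $X^*$ is the unique solution of (NN) when $n\ge C\sqrt N$, with $m$ proportional to $n$ in the biclique model. Outside the clique, their certificate is essentially a Wigner matrix with entries $1$ and $-p/(1-p)$. It therefore cannot work below $2\sigma\sqrt N$.

Feige and Krauthgamer [8] proved a $C\sqrt N$ guarantee for the Lovász number that tolerates a monotone adversary. Later work treats more general models and related programs [2, 9, 17]. In particular, Hajek, Wu and Xu [9] give necessary and sufficient conditions for a related semidefinite program, which at this scale differ by constant factors. The September 2026 account of Kunisky and Mao [12] still lists the guarantees of [3] and [8] with large or unspecified constants.

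For the unplanted graph, Juhász [11] showed that $\bar\vartheta(G_0)/\sqrt N$ lies asymptotically in $[\sigma/2,\,2\sigma]$. The same bounds hold for $\rho(G_0)/\sqrt N$. Feige and Grinberg [7] studied the problem of improving the upper bound for both parameters, using heuristic arguments; they call $\rho$ the spectral radius. Potechin and Xu [18] recently proved that $\bar\vartheta(G_0)=(1+o(1))\sqrt N$ for $p=1/2$. Their theorem concerns only the largest eigenvalue of a certificate, so it does not determine $\rho$.

### New results

Let $\lambda=y^{1/4}+y^{-1/4}$, and let $\mu$ be the measure on $[-\lambda,\lambda]$ with density

$$
\frac1{2\pi|x|}\sqrt{\Big(4-\big(x^2-y^{1/2}-y^{-1/2}\big)^2\Big)_+}.
$$

This is a symmetrized Marchenko–Pastur law of singular values, normalized by $\int x^2d\mu=1$. For $y=1$ it is the semicircle law on $[-2,2]$. Define $c\in(0,\lambda)$ and $\alpha=\alpha(p,y)$ by

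$$
\int|x|\,(|x|-c)_+\,d\mu=1-p,\qquad
\alpha=\left(\frac{c}{\int(|x|-c)_+\,d\mu}\right)^{1/2}. \tag{1}
$$

The first integral decreases strictly from $1$ to $0$ as $c$ runs over $[0,\lambda]$, so $c$ is well defined.

An event holds *with overwhelming probability* (w.o.p.) if its probability is at least $1-\exp(-N^\gamma)$ for some $\gamma>0$ and all large $N$. The exponent $\gamma$ may depend on all fixed parameters, but not on $m$ or $n$.

**Theorem 1.** *Fix $\varepsilon,\delta\in(0,1)$. In both models the following hold w.o.p.*

*(a) $|\rho(G_0)/\sqrt L-\alpha|\le\varepsilon$.*

*(b) If $\sqrt{mn}\ge(\alpha+\varepsilon)\sqrt L$ and $\min(m,n)\ge N^\delta$, then $X^*$ is the unique optimal solution of (NN). This remains true after deleting any set of non-planted edges.*

*(c) If $\sqrt{mn}\le(\alpha-\varepsilon)\sqrt L$, then $X^*$ is not optimal for (NN).*

The threshold for cliques is therefore $n=\alpha(p,1)\sqrt N$. For $p=1/2$, equation (1) gives $c\approx0.618$ and $\alpha\approx1.326$. For bicliques the threshold depends only on the product $mn$, and $m$ and $n$ need not be comparable.

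The constant is always strictly below $\lambda\sigma$, which is $2\sigma$ for cliques. Indeed, $p=\int|x|\min(|x|,c)\,d\mu\ge c/\lambda$ and $1-p<\lambda\int(|x|-c)_+d\mu$.

For the Lovász number, let $\mu$ be the semicircle law. Define $b\in(-2,2)$ and $\alpha_\vartheta(p)$ by

$$
\int x\,(x-b)_+\,d\mu=1-p,\qquad
\alpha_\vartheta(p)=\left(\frac{\int(b-x)_+\,d\mu}{\int(x-b)_+\,d\mu}\right)^{1/2}. \tag{2}
$$

Again the first integral decreases strictly from $1$ to $0$. Replacing $p$ by $1-p$ replaces $b$ by $-b$. Hence $\alpha_\vartheta(p)\,\alpha_\vartheta(1-p)=1$, and $\alpha_\vartheta(1/2)=1$.

**Theorem 2.** *Fix $\varepsilon>0$. In the clique model the following hold w.o.p.*

*(a) $|\bar\vartheta(G_0)/\sqrt N-\alpha_\vartheta(p)|\le\varepsilon$.*

*(b) If $n\ge(\alpha_\vartheta(p)+\varepsilon)\sqrt N$, then $\mathbf v\mathbf v^T/n$ is the unique optimal solution of (TH). This remains true after deleting any set of non-planted edges.*

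*(c) If $n\le(\alpha_\vartheta(p)-\varepsilon)\sqrt N$, then $\mathbf v\mathbf v^T/n$ is not optimal for (TH).*

The asymptotics in Theorem 2(a) for $p=1/2$ are due to Potechin and Xu, and Theorem 2(c) for $p=1/2$ follows from the classical lower bound on the Lovász number. To my knowledge, the rest of the two theorems is new.

These theorems determine the power of the two relaxations, and they do not go below the order $\sqrt N$. Other algorithms reach smaller multiples of $\sqrt N$ in the random clique model [1, 6, 12].

### Method

We build matching primal and dual certificates as spectral functions of one matrix, which is defined by an iteration. This construction is of the kind introduced by Potechin and Xu [18] for (TH) at $p=1/2$. The link between orthogonal polynomials and concatenations of graph matrices also appears there. See Jones and Pesenti [10] for a related calculus. No result of these papers is assumed.

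Potechin and Xu need sharp norm bounds for their graph matrices. We avoid such bounds. Instead, we remove any outlying eigenvalues by changing only the unconstrained entries of the certificate. The tool for this is a decoupling inequality whose loss is polynomial in the degree (Lemma 3). It is in the spirit of O'Donnell and Zhao [16]. Its combination with smooth test functions is inspired by the polynomial method of Chen, Garza-Vargas, Tropp and van Handel [5].

## 2. Conventions and standard tools

Let $\Gamma$ be the complete graph in the clique model and the complete bipartite graph in the biclique model. Until Section 7, matrices are indexed by the vertices of $\Gamma$. We write $R^\square$ for the $U\times V$ submatrix of $R$, so $R^\square=R$ in the clique model.

Let $J$ and $A$ be the adjacency matrices of $\Gamma$ and $G_0$. Put

$$
s=\sqrt{p(1-p)},\qquad S=(A-pJ)/s.
$$

For sets $F$ of edges of $\Gamma$, the products $S^F=\prod_{e\in F}S_e$ are orthonormal. Also $S_e^2=1+\kappa S_e$, where $\kappa=(1-2p)/s$. The symbol $\circ$ denotes the entrywise product.

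Put $\omega_i=y^{-1/2}$ for $i\in U$ and $\omega_i=y^{1/2}$ for $i\in V$. Then $\deg_\Gamma(i)/L=\omega_i+O(1/N)$.

A *polynomial matrix* is a sequence of random matrices, one for each $N$, with three properties:

* Its entries are polynomials in the $A_e$ whose degree is bounded independently of $N$.
* Its entries are bounded by $N^{O(1)}$.
* It is equivariant under permutations of the vertices that preserve $U$ and $V$.

Let $\|R\|_{\rm row}$ be the largest Euclidean norm of a row of $R$. Note that $\|RR'\|_{\rm row}\le\|R\|_{\rm row}\|R'\|$. A random quantity is "$o(1)$ w.o.p." if, for every fixed $\varepsilon>0$, its absolute value is at most $\varepsilon$ w.o.p. We call $R$ *negligible* if $\|R\|_{\rm row}=o(1)$ w.o.p.

We use the following known results.

**(T1) Hypercontractivity** [15, Chapter 10]. Let $Z$ be a polynomial of degree at most $d$ in the $A_e$. Then $\|Z\|_{L^q}\le(C_pq)^{d/2}\|Z\|_{L^2}$ for $q\ge2$, and $\|Z\|_{L^2}\le C_{p,d}\|Z\|_{L^1}$. Taking $q=N^{\eta/d}$ shows that, for each fixed $\eta>0$, we have $|Z|\le N^\eta\|Z\|_{L^1}$ w.o.p., uniformly in $Z$.

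**(T2) Bandeira–van Handel** [4, Corollary 3.12 and Remark 3.13]. Let $X$ be a symmetric $r\times r$ matrix whose entries on and above the diagonal are independent and centered. Suppose $|X_{ij}|\le a_*$ and $\sum_j\mathbb EX_{ij}^2\le a^2$ for all $i$. Then, for a universal constant $C$,
$$
\mathbb P(\|X\|\ge4a+t)\le r\exp\big(-t^2/(Ca_*^2)\big).
$$

**(T3) Polynomial approximation** [13]. A polynomial $Q$ of degree at most $d$ satisfies $|Q'(0)|\le2d^2\max_{[0,1]}|Q|$ (A. Markov). A $C^\infty$ function on a compact interval can be approximated uniformly within $O(D^{-3})$ by polynomials of degree at most $D$ (Jackson).

Finally, if $R$ is a polynomial matrix with $\|R\|_{\rm row}=O(1)$ w.o.p., then for every $\eta>0$

$$
\|R_{ij}\|_{L^2}=O(N^{-1/2})\ \text{ for } i\ne j,\qquad \max_{i\ne j}|R_{ij}|\le N^{-1/2+\eta}\ \text{ w.o.p.} \tag{3}
$$

To see this, note that $\mathbb E\|R\|_{\rm row}^2=O(1)$. By equivariance, each off-diagonal entry has the same law as at least $\min(M,N)-1$ entries of its row. This gives the first bound, and (T1) gives the second.

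## 3. A decoupling inequality

Let $\mathbb E_e$ denote expectation over $A_e$ alone. For a symmetric polynomial matrix $R$, define the symmetric matrix $\mathcal DR$ by $(\mathcal DR)_e=S_e\,\mathbb E_eR_e$ for edges $e$ of $\Gamma$. Its other entries are zero.

**Lemma 3.** *Let $R$ be a symmetric polynomial matrix of degree at most $d$. If $\|R\|_{\rm row}\le a$ w.o.p. for a constant $a>0$, then $\|\mathcal DR\|\le11(d+1)^2a$ w.o.p.*

*Proof.* Let $A'$ be an independent copy of $A$, and let $S'=(A'-pJ)/s$. Put $\Phi=S'\circ R(A)$. By (3) and (T2), applied conditionally on $A$, we have $\|\Phi\|\le5a$ w.o.p. Since always $\|\Phi\|\le N^{O(1)}$, it follows that $\mathbb E(\|\Phi\|-5a)_+\le\exp(-N^\gamma)$ for some $\gamma>0$ and all large $N$.

For $\theta\in[0,1]$, exchange $A_e$ and $A'_e$ with probability $\theta$, independently for each $e$. Let $\Phi_\theta$ be the resulting value of $\Phi$. It has the same law as $\Phi$. Put $Q(\theta)=\mathbb E[\Phi_\theta\mid A]$.

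Write $R_e=\sum_F\widehat R_e(F)S^F$. If $e$ is not exchanged, the entry $(\Phi_\theta)_e$ has conditional mean zero. If $e$ is exchanged, its first factor is $S_e$, and the variable $A_e$ in its second factor is averaged out. Therefore

$$
Q(\theta)_e=\theta\,S_e\sum_{F\not\ni e}(1-\theta)^{|F|}\,\widehat R_e(F)\,S^F .
$$

So $Q$ is a polynomial in $\theta$ of degree at most $d+1$, and $Q'(0)=\mathcal DR$.

By (T3) and the Hahn–Banach theorem, there is a signed measure $\xi$ on $[0,1]$, of total variation at most $2(d+1)^2$, that represents the derivative at $0$ on all polynomials of this degree. Thus $\mathcal DR=\int Q\,d\xi$, and

$$
\|\mathcal DR\|\le10(d+1)^2a+\int\mathbb E\big[(\|\Phi_\theta\|-5a)_+\,\big|\,A\big]\,d|\xi|(\theta).
$$

The last term has expectation at most $2(d+1)^2\exp(-N^\gamma)$. It is therefore at most $a$ w.o.p. ∎

Write $R\doteq R'$ if $R$ and $R'$ always agree on the diagonal and on the edges of $G_0$.

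**Corollary 4.** *Under the hypotheses of Lemma 3, there is a symmetric polynomial matrix $R^\sharp\doteq R$ with $\|R^\sharp\|\le C_p(d+2)^2a$ w.o.p.*

*Proof.* Take $R^\sharp=\operatorname{diag}(R)+(\sigma/p)\,\mathcal D(A\circ R)$. When $A_e=1$, we have $S_e=1/\sigma$ and $\mathbb E_e(A_eR_e)=pR_e$. So $R^\sharp\doteq R$. The norm bound follows from Lemma 3 applied to $A\circ R$. ∎

## 4. Orthogonal polynomials

For $\omega\in\{y^{1/2},y^{-1/2}\}$ define

$$
P_0^\omega=1,\qquad P_1^\omega=x,\qquad P_{k+1}^\omega=xP_k^\omega-\omega^{(-1)^{k-1}}P_{k-1}^\omega\quad(k\ge1). \tag{4}
$$

Let $\mathcal T$ be the semi-infinite symmetric tridiagonal matrix with zero diagonal and off-diagonal entries $\omega^{1/2},\omega^{-1/2},\omega^{1/2},\dots$. Then $P_k^\omega$ is the characteristic polynomial of its leading $k\times k$ submatrix $\mathcal T_k$.

Let $\nu_\omega$ be the spectral measure of $\mathcal T$ at the first basis vector. It is a symmetric probability measure on $[-\lambda,\lambda]$. The $P_k^\omega$ are orthogonal for $\nu_\omega$. Their squared norms are $\omega$ for odd $k$ and $1$ for even $k$.

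Applying (4) twice gives $P_{k+2}^\omega=(x^2-\omega-\omega^{-1})P_k^\omega-P_{k-2}^\omega$ for odd $k$, with $P^\omega_{-1}=0$. Hence

$$
P_{2l+1}^\omega(x)=x\,\mathsf U_l(x^2-\omega-\omega^{-1}),
$$

where the $\mathsf U_l$ are the orthonormal polynomials of the semicircle law. Orthogonality to $P_1^\omega$ now shows that $x^2-\omega-\omega^{-1}$ has the semicircle law under the probability measure $\omega^{-1}x^2\,d\nu_\omega$. A change of variables gives

$$
\nu_\omega=\omega\mu\quad\text{on }\mathbb R\setminus\{0\}. \tag{5}
$$

In the clique model, $\nu_1=\mu$.

Call $k\ge1$ *allowed* if we are in the clique model or if $k$ is odd. For allowed $k$, the polynomial $P_k:=P_k^\omega$ is the same for both values of $\omega$. These polynomials are orthonormal in $L^2(\mu)$.

Call a polynomial $f$ *admissible* if $0\le f'\le1$ on $[-\lambda,\lambda]$ and

$$
f=px+\sum_{k\ge2}c_kP_k,
$$

where the sum is over finitely many allowed $k$ and some $c_k$ is nonzero. Put

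$$
\beta(f)^2=p-\int f^2d\mu=s^2-\sum_{k\ge2}c_k^2 .
$$

**Lemma 5.**

*(a) If $f$ is admissible, then $\sum_{k\ge2}kc_k^2\le s^2$. In particular, $\beta(f)^2\ge s^2/2>0$.*

*(b) Let $f_*$ be a nonlinear, nondecreasing, 1-Lipschitz function on $[-\lambda,\lambda]$, and assume it is odd in the biclique model. If $\int f_*\,d\mu=0$ and $\int xf_*\,d\mu=p$, then $f_*$ is a uniform limit of admissible polynomials.*

*Proof.* (a) For allowed $k$,

$$
\frac{P_k(x)-P_k(z)}{x-z}=\sum_{j=0}^{k-1}P_j^\omega(x)\,P_{k-1-j}^{1/\omega}(z). \tag{6}
$$

To prove this, change the diagonal entries in $\det(z-\mathcal T_k)$ from $z$ to $x$, one at a time from the top. Step $j+1$ adds $x-z$ times the product of a leading and a trailing principal minor. The leading minor is $P_j^\omega(x)$. The trailing minor, read from the bottom, is $P_{k-1-j}^{1/\omega}(z)$, because $k$ is odd or $\omega=1$.

The products on the right of (6), over all $j$ and all allowed $k$, are orthonormal for $\nu_\omega\otimes\nu_{1/\omega}$. So $\Delta=(f(x)-f(z))/(x-z)$ has mean $p$ and second moment $p^2+\sum_{k\ge2}kc_k^2$ under this measure. Since $0\le\Delta\le1$, the second moment is at most $p$.

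(b) The Bernstein polynomials of $f_*$ on $[-\lambda,\lambda]$ converge uniformly to $f_*$. Their derivatives lie in $[0,1]$, and they are odd if $f_*$ is odd. Subtract their $\mu$-means. Then take a convex combination with the function $x$ or the function $0$ to make the coefficient of $P_1$ equal to $p$. Since $0<p<1$, these corrections tend to zero. The resulting polynomials are eventually nonlinear. ∎

## 5. Block sums

A *block* is a graph that is either a single edge or 2-connected. A block stays connected when any one vertex is deleted. For a graph $B$, let $|B|$ be its number of vertices, and let $S^B$ be the product of $S_e$ over its edges.

A *block sum* is a symmetric matrix $H$, supported on the edges of $\Gamma$, of the form

$$
H_e=\sum_{B\ni e}h(B,e)\,L^{-(|B|-1)/2}\,S^B .
$$

The sum is over blocks $B\subseteq\Gamma$ that contain the edge $e$. The coefficient $h(B,e)$ depends only on the isomorphism type of $(B,e)$, does not depend on $N$, and vanishes for all but finitely many types. An example is $S/\sqrt L$.

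Block sums form a vector space of polynomial matrices. Counting the copies of each type shows that

$$
L\,\mathbb E[H_eH'_e]=(H,H')+O(1/N)
$$

for a constant $(H,H')$. We say that $H$ has *unit variance* if $(H,H)=1$.

A *$k$-chain from $i$ to $j$* consists of distinct vertices $i=x_0,x_1,\dots,x_k=j$ and blocks $B_1,\dots,B_k\subseteq\Gamma$ with the following properties:

* $B_r$ contains the edge $x_{r-1}x_r$.
* $B_r$ and $B_{r+1}$ share only the vertex $x_r$.
* Non-consecutive blocks are vertex-disjoint.

The union $K$ of the blocks determines the chain, given $i$ and $j$. Indeed, the $B_r$ are the maximal blocks of $K$, and $x_1,\dots,x_{k-1}$ are its cut vertices. Put $H^{(0)}=\mathrm{Id}$, and for $k\ge1$ put

$$
H^{(k)}_{ij}=\sum_{k\text{-chains from }i\text{ to }j}\ \Big(\prod_{r=1}^kh(B_r,x_{r-1}x_r)\Big)\,L^{-(|K|-1)/2}\,S^K .
$$

Then $H^{(1)}=H$. For allowed $k$, the matrix $H^{(k)}$ is symmetric, has mean zero, and is supported on the edges of $\Gamma$.

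**Lemma 6.** *Let $H,H'$ be block sums, let $k,l\ge2$ be allowed, and let $ij$ be an edge of $\Gamma$. Then $H^{(k)}_{ij}$ does not depend on $A_{ij}$, the matrix $S\circ H^{(k)}$ is a block sum, and*

$$
L\,\mathbb E\big[H^{(k)}_{ij}\,H'^{\,(l)}_{ij}\big]\longrightarrow\mathbf 1_{k=l}\,(H,H')^k .
$$

*Proof.* The union of a $k$-chain from $i$ to $j$ does not contain the edge $ij$, and adding this edge makes it 2-connected. This proves the first two claims.

By orthonormality, the expectation vanishes for $k\ne l$. For $k=l$ it is the sum over all chains of

$$
\prod_{r=1}^k h(B_r,x_{r-1}x_r)\,h'(B_r,x_{r-1}x_r)\,L^{-(|B_r|-1)}.
$$

Dropping the distinctness and disjointness requirements changes this sum by $O(N^{-2})$, since each coincidence removes a free vertex. What remains is a sum over the walks of length $k$ from $i$ to $j$ in $\Gamma$. There are $(1+o(1))L^{k-1}$ such walks, and each contributes $(\mathbb E[H_eH'_e])^k$. ∎

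Let $\Omega=\operatorname{diag}(\omega_i)$.

**Lemma 7.** *If $H$ is a block sum of unit variance and $k\ge1$, then $H^{(k)}H-H^{(k+1)}-H^{(k-1)}\Omega$ is negligible.*

*Proof.* By (T1), it suffices to show that the $(i,j)$ entry has $L^2$ norm $O(N^{-1})$ for $i\ne j$ and $O(N^{-1/2})$ for $i=j$.

Expand $(H^{(k)}H)_{ij}$ using $S_e^2=1+\kappa S_e$. The terms are indexed by tuples $(x,K,B,F)$. Here $K$ is the union of a $k$-chain from $i$ to $x$, and $B$ is a block containing the edge $xj$. The edge set $F$ satisfies $K\triangle B\subseteq F\subseteq K\cup B$. Each term is a bounded coefficient times $L^{-(|K|+|B|-2)/2}S^F$.

Let $T$ be the set of common vertices of $K$ and $B$, so that $x\in T$. Let $I$ be the set of vertices of $K\cup B$, other than $i$ and $j$, that meet no edge of $F$. Every edge of $K\cup B$ at a vertex of $I$ lies in both $K$ and $B$. Hence the vertices of $I$ and all their neighbours lie in $T$.

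Group the terms into finitely many isomorphism types, keeping $i$ and $j$ fixed. For a given type, let $w$ be the number of vertices outside $I\cup\{i,j\}$. Then

$$
|K|+|B|-|T|=|\{i,j\}|+w+|I| .
$$

There are $O(L^w)$ possible sets $F$, and each arises from $O(L^{|I|})$ terms. By orthonormality, the total contribution of the type has $L^2$ norm

$$
O\big(L^{w/2+|I|-(|K|+|B|-2)/2}\big)=O\big(L^{(2-|\{i,j\}|-|T\setminus I|)/2}\big).
$$

This is small enough when $|T\setminus I|\ge2$. Two cases remain.

*Case 1: $I=\emptyset$ and $T=\{x\}$.* Appending $B$ to the chain gives a $(k+1)$-chain from $i$ to $j$. These terms sum to $H^{(k+1)}_{ij}$.

*Case 2: $I\ne\emptyset$ and $|T\setminus I|\le1$.* Since $B$ is connected and $j\notin I$, some vertex $z\notin I$ of $B$ has a neighbour in $I$. Then $T\setminus I=\{z\}$, so no edge of $B-z$ leaves $I$. Since $B-z$ is connected, $I$ consists of all vertices of $B$ other than $z$. This forces $z=j$.

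It follows that $B\subseteq K$, that $F=K\setminus B$, and that $B$ meets the rest of $K$ at most in $j$. So $B$ is a maximal block of $K$. It contains $x=x_k$, and hence $B=B_k$.

The vertex $x_{k-1}$ is not in $I$: it equals $i$ if $k=1$, and otherwise it meets $B_{k-1}\subseteq F$. Therefore $x_{k-1}=j$.

The terms of Case 2 thus correspond exactly to a $(k-1)$-chain from $i$ to $j$, together with a pair $(x,B)$ in which $B$ meets that chain only in $j$. For $k=1$, the chain is the single vertex $i=j$. The term of this chain in $H^{(k-1)}_{ij}$ is multiplied by

$$
\sum_{(x,B)}h(B,xj)^2L^{-(|B|-1)}=\sum_x\mathbb EH_{xj}^2+O(1/N)=\omega_j+O(1/N).
$$

These terms therefore sum to $(H^{(k-1)}\Omega)_{ij}$, up to an error of the permitted size. ∎

In the rest of the paper, $\min f$ and $\max f$ are taken over $[-\lambda,\lambda]$.

**Proposition 8.** *Let $H$ be a block sum of unit variance.*

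*(a) There is a constant $\Lambda>\lambda$ such that $\|H\|\le\Lambda$ w.o.p.*

*(b) For allowed $k$, the matrix $H^{(k)}-P_k(H)$ is negligible.*

*(c) For every continuous $r:\mathbb R\to\mathbb R$, we have $\max_i\big|r(H)_{ii}-\int r\,d\nu_{\omega_i}\big|=o(1)$ w.o.p.*

*(d) For every polynomial $f$ and every $\varepsilon>0$, there is a symmetric polynomial matrix $Y\doteq f(H)$ whose spectrum lies in $[\min f-\varepsilon,\ \max f+\varepsilon]$ w.o.p.*

*Proof.* (a) Lemma 7 with $k=1$ gives $\max_i|(H^2)_{ii}-\omega_i|=o(1)$ w.o.p. Since $\omega_i<\lambda^2$,

$$
\|H\|_{\rm row}\le\lambda\quad\text{w.o.p.} \tag{7}
$$

Define $R_e=H_e/S_e$ on the edges of $\Gamma$, with zeros elsewhere. Every block in the sum for $H_e$ contains $e$. So $R_e$ is a polynomial that does not depend on $A_e$, and $H=\mathcal DR$. Since $|S_e|$ is bounded below, $\|R\|_{\rm row}=O(1)$ w.o.p. Now apply Lemma 3.

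(b) Let $R_k$ be the matrix whose $i$th row is the $i$th row of $H^{(k)}-P_k^{\omega_i}(H)$. Then $R_0=R_1=0$. On the support of row $i$ of $H^{(k-1)}$, we have $\omega_j=\omega_i^{(-1)^{k-1}}$. So (4) and Lemma 7 show that

$$
R_{k+1}-R_kH+\Omega^{(-1)^{k-1}}R_{k-1}
$$

is negligible. By (a) and induction, every $R_k$ is negligible. This includes (b).

(c) For $k\ge1$, the diagonal of $H^{(k)}$ is zero and $\int P_k^{\omega_i}d\nu_{\omega_i}=0$. Since every $R_k$ is negligible, (c) holds for polynomials. It extends to continuous $r$ by (a) and uniform approximation on $[-\Lambda,\Lambda]$.

(d) Choose $\psi\in C^\infty(\mathbb R)$ that equals $f$ on $[-\lambda,\lambda]$ and takes values in $[\min f-\varepsilon/2,\ \max f+\varepsilon/2]$. For each $D\ge\deg f$, (T3) gives a polynomial $\psi_D$ of degree at most $D$ with $|\psi-\psi_D|\le C_1D^{-3}$ on $[-\Lambda,\Lambda]$.

Put $R=(f-\psi_D)(H)$. Its squared row norms are the diagonal entries of $(f-\psi_D)^2(H)$. The measures $\nu_{\omega_i}$ are supported in $[-\lambda,\lambda]$, where $f=\psi$. So (c) gives $\|R\|_{\rm row}\le2C_1D^{-3}$ w.o.p.

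The degree of $R$ is at most $D$ times the degree of $H$. Corollary 4 therefore gives $\|R^\sharp\|\le C_2/D$ w.o.p., where $C_2$ does not depend on $D$. Fix $D$ so large that $C_1D^{-3}+C_2/D\le\varepsilon/2$. Then $Y=\psi_D(H)+R^\sharp$ has the required properties. ∎

## 6. Certificates for the unplanted graph

**Proposition 9.** *Let $f$ be admissible, let $\beta=\beta(f)>0$, and let $\varepsilon>0$.*

*(a) There is a symmetric polynomial matrix $Y$ that equals $1$ on the diagonal and on the edges of $G_0$, such that w.o.p. the spectrum of $Y/\sqrt L$ lies in $[\beta^{-1}\min f-\varepsilon,\ \beta^{-1}\max f+\varepsilon]$.*

*(b) There is a matrix $X$ supported on the edges of $G_0$ such that w.o.p.*

$$
\sum_{i,j}X^\square_{ij}\ge(\beta-\varepsilon)L^{3/2},\qquad \|X^\square\|_*\le\Big(\int|x-f(x)|\,d\mu+\varepsilon\Big)L .
$$

*Proof.* **The iteration.** Write $f=px+\sum_{k\ge2}c_kP_k$. Starting from $H_0=0$, define

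$$
g_t=\sum_{k\ge2}c_kH_t^{(k)},\qquad H_{t+1}=\frac1s\,S\circ\Big(\frac\beta{\sqrt L}J-g_t\Big). \tag{8}
$$

By Lemma 6, every $H_t$ is a block sum, and

$$
(H_{t+1},H_{t'+1})=\varphi\big((H_t,H_{t'})\big),\qquad\text{where }\ \varphi(z)=s^{-2}\Big(\beta^2+\sum_{k\ge2}c_k^2z^k\Big).
$$

Hence $(H_t,H_{t'})=q_{\min(t,t')}$, where $q_0=0$ and $q_{t+1}=\varphi(q_t)$.

The function $\varphi$ is increasing and strictly convex on $[0,1]$. It satisfies $\varphi(1)=1$, and $\varphi'(1)\le1$ by Lemma 5(a). So $\varphi(z)>z$ on $[0,1)$, and $q_t$ increases strictly to $1$.

**Exact feasibility.** Fix a large $t$, independent of $N$, and put

$$
Z=pH_{t+1}+g_t,\qquad X=\frac\beta{\sqrt L}J+(1-p)H_{t+1}-g_t .
$$

Both matrices are supported on the edges of $\Gamma$. The factor $S_e/s$ in (8) equals $1/p$ if $A_e=1$, and equals $-1/(1-p)$ if $A_e=0$. Therefore $Z_e=\beta/\sqrt L$ whenever $A_e=1$, and $X_e=0$ whenever $A_e=0$.

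**Spectral form.** Let $\tau_t=\sqrt{q_{t+1}-q_t}$. The block sums $H=H_t/\sqrt{q_t}$ and $H'=(H_{t+1}-H_t)/\tau_t$ have unit variance. Define

$$
f_t=p\sqrt{q_t}\,x+\sum_{k\ge2}c_k\,q_t^{k/2}P_k,\qquad r_t=\sqrt{q_t}\,x-f_t .
$$

We have $H_t^{(k)}=q_t^{k/2}H^{(k)}$. So Proposition 8(b) gives a negligible symmetric polynomial matrix $R$ such that

$$
Z=f_t(H)+p\tau_tH'+R,\qquad X=\frac\beta{\sqrt L}J+r_t(H)+(1-p)\tau_tH'-R . \tag{9}
$$

As $t\to\infty$, we have $\tau_t\to0$. Also $f_t\to f$ and $r_t\to x-f$, uniformly on $[-\lambda,\lambda]$.

**Proof of (a).** Let $\varepsilon'>0$. Apply Proposition 8(d) to $f_t(H)$ and to $p\tau_tH'$, and apply Corollary 4 to $R$. Adding the results gives a symmetric polynomial matrix $Z'\doteq Z$. W.o.p. its spectrum lies within distance $p\tau_t\lambda+\varepsilon'$ of $[\min f_t,\max f_t]$. Take $Y=\mathrm{Id}+(\sqrt L/\beta)Z'$, with $t$ large and $\varepsilon'$ small.

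**Proof of (b).** We estimate the four terms of $X$ in (9). All estimates hold w.o.p.

The entries of $J^\square$ sum to $L^2-O(N)$. The two middle terms have bounded spectral norm, so they contribute $O(N)$ to the sum of entries. The last term contributes at most $O(N^{3/2})\|R\|_{\rm row}=o(N^{3/2})$. This proves the first inequality.

For the nuclear norm, the first term contributes $O(\sqrt N)$. The nuclear norm of a matrix is at most the sum of its row norms. So by (7), the last two terms contribute at most $(\lambda\tau_t+o(1))M$.

For the remaining term we use the identity

$$
\|r_t(H)^\square\|_*=\sum_{i\in U}\big(|r_t|(H)\big)_{ii}.
$$

This is immediate in the clique model. In the biclique model $r_t$ is odd, so $r_t(H)$ vanishes on $U\times U$ and on $V\times V$. The $U\times U$ submatrix of $|r_t|(H)$ is then the square root of $r_t(H)^\square\,(r_t(H)^\square)^T$, which gives the identity.

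Now apply Proposition 8(c) and (5). We have $M\omega_i/L\to1$ for $i\in U$, and $r_t(0)=0$ in the biclique model. So the sum equals $\big(\int|r_t|\,d\mu+o(1)\big)L$. Taking $t$ large finishes the proof. ∎

### Proof of Theorem 1(a)

Take $f_*(x)=\max(-c,\min(x,c))$, and put $\ell=\int(|x|-c)_+d\mu$. By (1), $\int xf_*\,d\mu=p$. Moreover,

$$
\int|x-f_*|\,d\mu=\ell,\qquad p-\int f_*^2\,d\mu=\int f_*\,(x-f_*)\,d\mu=c\ell .
$$

By Lemma 5(b), there are admissible polynomials $f$ that converge uniformly to $f_*$. Along this sequence, $\beta(f)\to\sqrt{c\ell}$.

Since $c/\sqrt{c\ell}=\alpha$, Proposition 9(a) gives, for every $\varepsilon>0$, a certificate $Y$ with

$$
\|Y\|\le(\alpha+\varepsilon)\sqrt L\quad\text{w.o.p.} \tag{10}
$$

This is the upper bound on $\rho(G_0)$. For the lower bound, rescale the matrix $X^\square$ of Proposition 9(b) so that its entries sum to $1$. Since also $\sqrt{c\ell}/\ell=\alpha$, this gives $\rho(G_0)\ge(\alpha-\varepsilon)\sqrt L$ w.o.p. ∎

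### Proof of Theorem 2(a)

Now put $\ell=\int(x-b)_+d\mu$ and take $f_*(x)=\min(x,b)+\ell$. Then $\int f_*\,d\mu=0$, and $\int xf_*\,d\mu=p$ by (2). Moreover,

$$
\max f_*=b+\ell=\int(b-x)_+\,d\mu,\qquad p-\int f_*^2\,d\mu=\int f_*\,(x-f_*)\,d\mu=(b+\ell)\,\ell .
$$

Lemma 5(b) and Proposition 9(a) give, for every $\varepsilon>0$, a certificate $Y$ with

$$
\lambda_{\max}(Y)\le(\alpha_\vartheta(p)+\varepsilon)\sqrt N\quad\text{and}\quad\|Y\|=O(\sqrt N)\qquad\text{w.o.p.} \tag{11}
$$

This is the upper bound. For the lower bound, apply the upper bound to the complement $\overline{G_0}\sim G(N,1-p)$. Then use Lovász's inequality $\bar\vartheta(G_0)\,\bar\vartheta(\overline{G_0})\ge N$ from [14], together with $\alpha_\vartheta(p)\,\alpha_\vartheta(1-p)=1$. ∎

## 7. Planting

We now turn a certificate for $G_0$ into a certificate for $G$, with no loss in the leading constant. As in [3], we use the non-edges to balance row and column sums. The additional point is that this correction is close to an orthogonal projection, which cannot increase the norm.

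Let $\Pi_U=\mathrm{Id}-\mathbf u\mathbf u^T/m$ and $\Pi_V=\mathrm{Id}-\mathbf v\mathbf v^T/n$.

**Lemma 10.** *Let $Y$ be a symmetric polynomial matrix that equals $1$ on the diagonal and on the edges of $G_0$, with $\|Y\|=O(\sqrt N)$ w.o.p. Suppose that $\min(m,n)\ge N^\delta$ and $N=O(mn)$. Then w.o.p. there is a matrix $W\in\mathbb R^{U\times V}$, symmetric in the clique model, such that:*

1. *$\mathbf u\mathbf v^T+W$ equals $1$ on $E(G)$;*
2. *$W\mathbf v=0$ and $\mathbf u^TW=0$;*
3. *$\|W-\Pi_UY^\square\Pi_V\|=o(\sqrt{mn})$.*

*Proof.* Apply (3) to $Y/\sqrt N$ and use (T1). The entries of $Y$ then have bounded fourth moments, and $\max|Y_{ij}|\le N^{\delta/4}$ w.o.p.

**Step 1: the planted submatrix is small.** Let $Y_*$ be the $U^*\times V^*$ submatrix of $Y$. By equivariance, $\mathbb E[Y_{ij}Y_{i'j}Y_{i'j'}Y_{ij'}]$ has a common value $\zeta$ whenever $i,i'\in U$ and $j,j'\in V$ are four distinct vertices. For all other quadruples it is $O(1)$. Summing over all quadruples gives

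$$
(1+o(1))M^2N^2\zeta+O(N^3)=\mathbb E\operatorname{tr}\big[(Y^\square (Y^\square)^T)^2\big]\le M\,\mathbb E\|Y\|^4=O(N^3).
$$

The trace is nonnegative, so $|\zeta|=O(1/N)$. Summing only over the planted sets now gives

$$
\mathbb E\operatorname{tr}\big[(Y_*Y_*^T)^2\big]=O\big(m^2n^2/N+m^2n+mn^2\big)=O(m^2n^2N^{-\delta}).
$$

This trace is a nonnegative polynomial of bounded degree, and it is at least $\|Y_*\|^4$. By (T1), $\|Y_*\|=o(\sqrt{mn})$ w.o.p.

**Step 2: definition of $W$.** For $j\in V\setminus V^*$, put

$$
a_j=\sum_{i\in U^*}Y_{ij},\qquad d_j=\sum_{i\in U^*}(1-A_{ij}).
$$

By Hoeffding's inequality, w.o.p. $d_j\ge(1-p)m/2$ for all such $j$. Define $W$ as follows:

* On $U^*\times V^*$, set $W=0$.
* On $(U\setminus U^*)\times(V\setminus V^*)$, set $W=Y$.
* For $i\in U^*$ and $j\notin V^*$, set $W_{ij}=Y_{ij}-(1-A_{ij})\,a_j/d_j$.
* On $(U\setminus U^*)\times V^*$, use the same rule with rows and columns exchanged.

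Properties 1 and 2 hold by construction.

**Step 3: comparison with the projection.** Let $Y^\circ$ be $Y^\square$ with its $U^*\times V^*$ submatrix replaced by zero. By Step 1, it suffices to show that $\|W-\Pi_UY^\circ\Pi_V\|=o(\sqrt{mn})$.

This difference is supported on $U^*\times(V\setminus V^*)$ and $(U\setminus U^*)\times V^*$. The two parts are treated in the same way, so consider the first. Its entries are

$$
-\Big(1-A_{ij}-\frac{d_j}m\Big)\frac{a_j}{d_j}.
$$

Let $\bar A=(p-A_{ij})_{i\in U^*,\,j\notin V^*}$ and $\Xi=\operatorname{diag}(a_j/d_j)$. The submatrix above is obtained from $-\bar A\,\Xi$ by subtracting from each column its mean. Its norm is therefore at most $\|\bar A\,\Xi\|$.

The entry bound on $Y$ gives $\|\Xi\|=O(N^{\delta/4})$. Since $\sum_j a_j^2\le m\|Y\|^2$, the Frobenius norm satisfies $\|\Xi\|_F^2=O(N/m)$.

The diagonal entries of $\bar A^T\bar A$ are at most $m$. Each off-diagonal entry is a sum of $m$ independent centered variables in $[-1,1]$. By Hoeffding's inequality, w.o.p. all off-diagonal entries are at most $m^{3/4}$ in absolute value. Bounding the off-diagonal part of $\Xi\bar A^T\bar A\,\Xi$ by its Frobenius norm, we get

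$$
\|\bar A\,\Xi\|^2\le m\|\Xi\|^2+m^{3/4}\|\Xi\|_F^2=O\big(mN^{\delta/2}+Nm^{-1/4}\big)=o(mn).
$$

This proves property 3. ∎

### Proof of Theorem 1(b) and (c)

For (b), take $Y$ from (10) with $\varepsilon/2$ in place of $\varepsilon$, and take $W$ from Lemma 10. Then w.o.p.

$$
\|W\|\le\|Y\|+o(\sqrt{mn})<\sqrt{mn}.
$$

Put $Y'=\mathbf u\mathbf v^T+W$. By property 2, the largest singular value of $Y'$ is $\sqrt{mn}$. It is simple, and its singular vectors are proportional to $\mathbf u$ and $\mathbf v$. By property 1, every $X$ that is feasible for (NN) satisfies

$$
1\le\sum_{i,j}X_{ij}=\langle Y',X\rangle\le\sqrt{mn}\,\|X\|_* .
$$

The matrix $X^*$ attains equality throughout, so it is optimal. Conversely, suppose equality holds throughout for $X$. Then every pair of singular vectors of $X$ with nonzero singular value is a top singular pair of $Y'$. So $X$ is a multiple of $\mathbf u\mathbf v^T$ whose entries sum to $1$, and $X=X^*$.

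Deleting non-planted edges shrinks the feasible set and keeps $X^*$ feasible. So $X^*$ remains the unique optimum.

For (c), adding edges enlarges the feasible set. By part (a), w.o.p.

$$
\rho(G)\ge\rho(G_0)>\sqrt{mn}=1/\|X^*\|_* .
$$

So $X^*$ is not optimal. ∎

### Proof of Theorem 2(b) and (c)

For (b), take $Y$ from (11) with $\varepsilon/2$ in place of $\varepsilon$, and apply Lemma 10 with $\delta=1/3$. Then w.o.p.

$$
\lambda_{\max}(W)\le\max(\lambda_{\max}(Y),0)+o(n)<n .
$$

So $n$ is the largest eigenvalue of $Y'=\mathbf v\mathbf v^T+W$. It is simple, with eigenvector $\mathbf v$. Every $X$ that is feasible for (TH) satisfies $\sum X_{ij}=\langle Y',X\rangle\le n$, with equality exactly when $X=\mathbf v\mathbf v^T/n$. Edge deletions are handled as before.

For (c), part (a) gives $\bar\vartheta(G)\ge\bar\vartheta(G_0)>n$ w.o.p. ∎
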